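\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em,itemsep=0.3\baselineskip}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Optimal Regularity for Prevalent Potentials]
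{Optimal Regularity of the Density of States for Prevalent Analytic
One-Frequency Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha$ be Diophantine. For the operators
\[
 (H_xu)_j=u_{j+1}+u_{j-1}+V(x+j\alpha)u_j,
\]
we prove that a prevalent real-analytic potential $V$ on any given strip
has $\frac12$-H\"older integrated density of states and Lyapunov exponent
on the whole real line. No condition is placed on the size of $V$ or on
the acceleration $\omega$. On compact sets of energies with positive
Lyapunov exponent, the density of states measure obeys the stronger bound
\[
 \cN(S)\le C\Bigl(\int_S\omega(E)\,dE\Bigr)^{1/2}
 \qquad\text{for every Borel set }S,
\]
and it has exact square-root order at every gap edge. The exponent
$1/(2\omega)$, which is known to occur for special potentials, is therefore
exceptional when $\omega\ge2$. The proof studies the slopes of Dirichlet
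eigenvalues as functions of the phase. Variations of the potential exclude
triple degeneracies and give a Morse estimate with a subexponential loss.
A comparison between volumes removes the loss.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The known H\"older exponent for the integrated density of states
of an analytic quasiperiodic operator deteriorates as the acceleration
grows. We show that this deterioration is confined to a negligible set of
potentials, although high acceleration is not.

Let $\T=\R/\Z$, and let $\|x\|_\T$ be the distance from $x$ to $\Z$. Given
$\rho>0$, denote by $X=C^\omega_\rho(\T,\R)$ the Banach space of
$1$-periodic functions that are real on $\R$, holomorphic for
$|\operatorname{Im}z|<\rho$, and continuous up to the boundary, with the
supremum norm. Throughout, the frequency is Diophantine: for some
$\kappa>0$ and $\tau>1$,
\begin{equation}\label{eq:DC}
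 \|q\alpha\|_\T\ge\kappa|q|^{-\tau},\qquad q\in\Z\setminus\{0\}.
\end{equation}

For $V\in X$ and $x\in\T$, consider
\[
 (H_xu)_j=u_{j+1}+u_{j-1}+V(x+j\alpha)u_j\qquad\text{on }\ell^2(\Z).
\]
Its spectrum $\Sigma$ does not depend on $x$. The density of states
measure is
\[
 \cN(S)=\int_\T\langle\delta_0,\one_S(H_x)\delta_0\rangle\,dx,
\]
and $E\mapsto\cN((-\infty,E])$ is the integrated density of states (IDS).
The transfer matrices are
\[
 A(z,E)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix},\qquad
 A_n(z,E)=A(z+(n-1)\alpha,E)\cdots A(z,E).
\]
They define the Lyapunov exponent $L(E)=L(E,0)$ and the acceleration by
\[
 L(E,y)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x+iy,E)\|\,dx,
 \qquad
 \omega(E)=\frac1{2\pi}\partial_y^+L(E,0).
\]
Since $L(E,\cdot)$ is even and convex, $\omega$ is a nonnegative, locally
bounded Borel function. By \cite{Avila15} it takes integer values.

\begin{definition}
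Following \cite{HSY92}, we call a Borel set $\mathcal P\subset X$
\emph{prevalent} if some compactly supported probability measure on $X$
gives full measure to every translate of $\mathcal P$.
\end{definition}

Near a spectral energy with $L>0$ and acceleration $k$, the IDS is
H\"older continuous with every exponent below $1/(2k)$; this was proved by
Han--Schlag under a strong Diophantine condition \cite{HS26}. Ye--You have
constructed potentials at which $1/(2k)$ is the true exponent \cite{YY26}.
One cannot reduce to $k=1$ by perturbing the potential. Indeed,
Liang--Wang--Xu \cite{LWX26} and Li--Wang--Wang--Zhou \cite{LWWZ26},
answering a question of Avila, found higher accelerations on spectral sets
of positive measure, and by \cite{LWWZ26} this happens on open sets of
potentials. These results leave open the regularity for a typical
potential. The next theorem determines it.

\begin{theorem}\label{thm:main}
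Let $\rho>0$ and let $\alpha$ satisfy \eqref{eq:DC}. There is a prevalent
set $\mathcal P\subset C^\omega_\rho(\T,\R)$ such that the following hold
for every $V\in\mathcal P$.
\begin{enumerate}
\item The IDS and the Lyapunov exponent are $\frac12$-H\"older continuous
on $\R$.
\item For every compact set $J\subset\{E:L(E)>0\}$ there is $C$ such that
\begin{equation}\label{eq:main}
 \cN(S)\le C\Bigl(\int_S\omega(E)\,dE\Bigr)^{1/2}
 \qquad\text{for every Borel set }S\subset J.
\end{equation}
In particular, $\cN$ has a density on $J$ that belongs to weak $L^2$, and
hence to $L^p$ for all $p<2$.
\item If $E_*$ is an endpoint of a component of $\R\setminus\Sigma$ and
$L(E_*)>0$, then there are $c,C>0$ such that
\[
 c\sqrt t\le\cN([E_*-t,E_*+t])\le C\sqrt t,\qquad 0<t\le1.
\]
\end{enumerate}
\end{theorem}

Gap edges are dense in $\Sigma\cap\{L>0\}$ \cite{GJY26}; see also
\cite{HSYang26}. By (iii), on any open interval meeting this set the
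exponent $\frac12$ cannot be raised, and the density is not in $L^2$.
Parts (ii) and (iii) are proved from the standard facts listed at the end
of this section. For the energies with $L=0$ in part (i) we quote theorems
of Avila and Avila--Jitomirskaya. We do not claim that $\mathcal P$ is open
or residual.

H\"older continuity at positive Lyapunov exponent is due to
Goldstein--Schlag \cite{GS01}, who later obtained every exponent below
$1/(2d)$ near trigonometric polynomials of degree $d$ \cite{GS08}. Bourgain
had obtained every exponent below $\frac12$ for the almost Mathieu operator
at large coupling \cite{Bourgain00}. General analytic potentials at large
coupling are treated in \cite{CSZ26}. The exponent $\frac12$ itself is
known in the almost reducible regime and for noncritical almost Mathieu
operators \cite{AJ10,AJ11}, for large cosine-type potentials \cite{XGW20},
and for noncritical type~I operators \cite{GJ24}. Among analytic
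potentials, these results do not reach higher acceleration. Weak-$L^2$
bounds for spectral densities in the subcritical regime appear in
\cite{WZ26}.

\subsection*{Proof strategy and organization}

Let $\lambda(x)$ run over the Dirichlet eigenvalues of a long interval. We
separate the states with $|\lambda'|<v$ from the others. The others are
controlled by the number of real solutions of $\lambda(x)=E$, which is at
most $2\omega(E)$ per site on average. This is one half of the relation
between zeros and acceleration developed in \cite{HS26,LWX26}. If the
states with $|\lambda'|<v$ have density $O(v)$, we obtain
\[
 \cN(S)\le Cv+\frac2v\int_S\omega(E)\,dE,
\]
and \eqref{eq:main} follows by optimizing in $v$.

The bound $O(v)$ comes from a Morse estimate. For a prevalent potential,
every $\eta>0$, and large $N$, the eigenvalues on $[-N,N]$ satisfy
\[
 |\lambda'|+g_\lambda|\lambda''|\ge e^{-N^\eta},
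\]
where $g_\lambda$ is the distance to the next eigenvalue. It follows that
the density of states with $|\lambda'|<v$ is almost exactly linear in $v$
below $e^{-10N^\eta}$. This density is also almost independent of the
volume above $e^{-N^\beta/10}$, for a fixed $\beta>0$. For $\eta<\beta$
the two ranges overlap, and the subexponential loss disappears.

Several ingredients have precedents. Slopes of Dirichlet eigenvalues were
used to study the IDS in \cite{GS08,GS11}, and Lemma~\ref{lem:centers} is a
simple relative of the zero counts in \cite{GS08}. The separation of
localized eigenvalues and the analysis of two resonant levels go back to
Sinai and Fr\"ohlich--Spencer--Wittwer \cite{Sinai87,FSW90}. Chan varied
the potential to make eigenvalue functions nondegenerate, for $C^3$
potentials at large coupling \cite{Chan08}; a related use of auxiliary
parameters is made in \cite{Chulaevsky12}. Analytic variations that control
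all $N$ sites have exponentially small amplitude, so we control only the
sites that carry the relevant eigenfunctions.

In Section~\ref{sec:criterion} we show that the Morse estimate implies
\eqref{eq:main}. Section~\ref{sec:reduction} deduces
Theorem~\ref{thm:main} from the prevalence of that estimate.
Section~\ref{sec:prevalence} excludes degenerate configurations of
localized eigenvalues, and Section~\ref{sec:morse} passes from localized
eigenvalues to all eigenvalues. The lower bound at gap edges is in
Appendix~\ref{app:edge}.

\subsection*{Notation and preliminary facts}

Intervals of sites are subsets of $\Z$. We write $|\cdot|$ for cardinality
and for Lebesgue measure. Constants $c,C>0$ may depend on the frequency,
the strip, the potential, and the energy range under consideration. They
never depend on a phase or a scale.

For a finite interval $\Lambda$, let $H_\Lambda(x)$ be the Dirichlet
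restriction of $H_x$. Vectors on $\Lambda$ are extended by zero. The
eigenvalues of $H_\Lambda(x)$ are simple. Listed in increasing order, they
are real-analytic functions on $\T$, which we call the \emph{branches} of
$\Lambda$. For a branch $\lambda$, let $\psi_\lambda(x)$ be a real unit
eigenvector, locally analytic in $x$, and put
\[
 g_\lambda(x)=\min\bigl\{1,\
 \dist\bigl(\lambda(x),\operatorname{spec}H_\Lambda(x)\setminus\{\lambda(x)\}\bigr)\bigr\}.
\]
Primes denote derivatives in $x$. Perturbation theory gives
\begin{equation}\label{eq:FH}
 \lambda'=\langle\psi_\lambda,H_\Lambda'\psi_\lambda\rangle,\qquad
 \lambda''=\langle\psi_\lambda,H_\Lambda''\psi_\lambda\rangle
 +2\sum_{\mu\ne\lambda}
 \frac{\langle\psi_\mu,H_\Lambda'\psi_\lambda\rangle^2}{\lambda-\mu}.
\end{equation}
The eigenpair extends holomorphically to the disc of radius $cg_\lambda(x)$
about $x$. There the eigenvalue moves by at most $g_\lambda(x)/2$ and the
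eigenvector stays bounded. Hence, uniformly in $\Lambda$,
\begin{equation}\label{eq:Cauchy}
 |\lambda^{(k)}|\le Cg_\lambda^{1-k},\quad
 \|\psi_\lambda^{(k)}\|\le Cg_\lambda^{-k}\quad(1\le k\le3),\qquad
 |g_\lambda(x)-g_\lambda(y)|\le C|x-y|.
\end{equation}

Put $P_\Lambda(x,E)=\det(E-H_\Lambda(x))$ and $P_\varnothing=1$. Up to
sign, the entries of $A_{b-a+1}(x+a\alpha,E)$ are $P_{[a,b]}$,
$P_{[a+1,b]}$, $P_{[a,b-1]}$, and $P_{[a+1,b-1]}$. If $H_xu=Eu$ at the
sites of $[a,b]$, Cramer's rule gives
\begin{equation}\label{eq:Poisson}
 P_{[a,b]}\,u_j=P_{[j+1,b]}\,u_{a-1}+P_{[a,j-1]}\,u_{b+1},
 \qquad a\le j\le b.
\end{equation}
As $M\to\infty$, the measures
\[
 \cN_M=\frac1{2M+1}\int_\T\sum_\lambda\delta_{\lambda(x)}\,dx,
 \qquad\lambda\text{ ranging over the branches of }[-M,M],
\]
converge weakly to $\cN$. The Thouless formula states that
$L(E)=\int\log|E-E'|\,d\cN(E')$.

The function $L$ is continuous \cite{BJ02}. Together with unique ergodicity
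\cite{Furman97}, this gives, for each $\epsilon>0$ and each compact set
$J\subset\R$,
\begin{equation}\label{eq:upper}
 \|A_n(x,E)\|\le C_\epsilon e^{n(L(E)+\epsilon)},
 \qquad n\ge0,\quad x\in\T,\quad E\in J.
\end{equation}
Finally, by the large deviation theorem of Bourgain--Goldstein \cite{BG00},
there is $\sigma\in(0,1)$ such that, for all large $n$ and all $E\in J$,
\begin{equation}\label{eq:LDT}
 \bigl|\{x\in\T:\log\|A_n(x,E)\|<nL(E)-n^{1-\sigma}\}\bigr|
 \le e^{-n^\sigma}.
\end{equation}

\section{Slopes of Dirichlet eigenvalues and the density of states}
\label{sec:criterion}

\noindent We first show that an eigenvector decays away from a bounded
number of sites. We then formulate the Morse property and use it to
estimate the distribution of small slopes. A count of real zeros completes
the proof of the regularity criterion, Theorem~\ref{thm:criterion}.

In this section $V\in X$ is fixed, and $J$ is a compact interval on which
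$L\ge\gamma>0$.

\subsection{Singular sites and decay of eigenvectors}

Let $(x,E)\in\T\times J$. A site $j$ is \emph{$n$-regular} for $(x,E)$ if
\[
 \|A_{2n}(x+(j-n)\alpha,E)\|\ge e^{2nL(E)-\gamma n/4},
\]
and \emph{$n$-singular} otherwise.

\begin{lemma}\label{lem:centers}
There is an integer $D$ with the following property. For all large $n$ and
all $(x,E)\in\T\times J$, every interval $\Lambda$ with
$|\Lambda|\le\exp(n^{\sigma/2})$ contains a set $Z$ of at most $D$ sites,
including both endpoints of $\Lambda$, such that every $n$-singular site of
$\Lambda$ is within distance $n$ of $Z$.
\end{lemma}

\begin{proof}
Let $f(z)$ be the sum of the squares of the entries of $A_{2n}(z,E)$. It is
holomorphic and bounded by $e^{Cn}$ on the strip. Truncating its Fourier
series gives a real trigonometric polynomial $p$ of degree at most $Cn$
with $|f-p|\le1$ on $\T$. The set
\[
 U=\{y\in\T:p(y)<e^{4nL(E)-\gamma n/4}\}
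\]
has at most $Cn$ components, and $|U|\le e^{-n^\sigma}$ by \eqref{eq:LDT}.
By \eqref{eq:DC}, an orbit segment of length $2\exp(n^{\sigma/2})$ meets
each component at most once. It therefore visits $U$ at most $Cn$ times.

We have $\|A_{2n}(y+\alpha,E)\|\le C\|A_{2n}(y,E)\|$. Hence there is
$c\in(0,1)$ such that, whenever $j$ is singular,
\[
 x+(j-n+i)\alpha\in U,\qquad 0\le i\le cn.
\]
So a family of singular sites of $\Lambda$ with mutual distances greater
than $n$ has at most $C/c$ members. Take a maximal such family and add the
endpoints of $\Lambda$.
\end{proof}

We call the elements of $Z$ \emph{centers}. For each regular site $j$,
choose an interval $I(j)=[a,b]$ with $a\in\{j-n,j-n+1\}$,
$b\in\{j+n-2,j+n-1\}$, and
\[
 |P_{I(j)}(x,E)|\ge\tfrac12e^{2nL(E)-\gamma n/4}.
\]
An interval $\Lambda'\subset\Lambda$ is \emph{admissible} if its left
endpoint is the left endpoint of $\Lambda$ or of some
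$I(j)\subset\Lambda'$, and likewise on the right. In particular, $\Lambda$
is admissible.

\begin{lemma}\label{lem:decay}
In the setting of Lemma~\ref{lem:centers}, there is $C_0$ such that the
following hold for large $n$ whenever $|y-x|+|E'-E|\le e^{-C_0n}$.
\begin{enumerate}
\item If $j$ is $n$-regular for $(x,E)$ and $H_yu=E'u$ on $I(j)$, then
\begin{equation}\label{eq:onestep}
 |u_j|\le e^{-\gamma n/2}\max_{|i-j|\le2n}|u_i|.
\end{equation}
\item If $\Lambda'$ is admissible and $\psi$ is a unit eigenvector of
$H_{\Lambda'}(y)$ with eigenvalue $E'$, then
\begin{equation}\label{eq:decay}
 |\psi_j|\le\exp\{-\tfrac\gamma4(\dist(j,Z)-n)\},\qquad j\in\Lambda'.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_0$ so that determinants of length at most $2n$ change by at most
$1$ between $(x,E)$ and $(y,E')$. By \eqref{eq:upper}, those of length at
most $n$ are then bounded by $e^{nL(E)+\gamma n/8}$. In \eqref{eq:Poisson},
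the ratio of either coefficient on the right to $P_{I(j)}$ is thus
$O(e^{-5\gamma n/8})$. This proves (i).

For (ii), let $k\in\Lambda'$ and $\dist(k,Z)>n$. Then $k$ is regular and
$I(k)\subset\Lambda$. If $I(k)\subset\Lambda'$, then \eqref{eq:onestep}
holds for $\psi$ at $k$. Otherwise $I(k)$ extends beyond an endpoint of
$\Lambda'$, say the right one, $b$. Then $b$ is the right endpoint of some
$I(j)\subset\Lambda'$, and $j\le k\le b$. Apply \eqref{eq:Poisson} on
$I(j)$ at the site $k$. Since $\psi_{b+1}=0$ and $b-k\le n$, we again
obtain \eqref{eq:onestep} at $k$. Iteration gives \eqref{eq:decay}.
\end{proof}

\subsection{The distribution of small slopes}

\begin{definition}\label{def:Morse}
The potential $V$ has the \emph{Morse property on $J$} if for every
$\eta\in(0,1)$ there is $\delta>0$ such that, for all large $N$, there is a
set $\Theta_N\subset\T$ with $|\Theta_N|\le e^{-N^\delta}$ and the
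following property. For every interval $\Lambda\subset[-N,N]$, every branch
$\lambda$ of $\Lambda$, and every $x$ with $\lambda(x)\in J$,
\begin{enumerate}
\item $|\lambda'(x)|+g_\lambda(x)|\lambda''(x)|\ge e^{-N^\eta}$;
\item $g_\lambda(x)\ge e^{-N^\eta}$ unless $x\in\Theta_N$.
\end{enumerate}
\end{definition}

For the rest of the section, assume that $V$ has the Morse property on $J$.
Let $J'$ be a compact subset of the interior of $J$. Choose a Lipschitz
function $\chi:\R\to[0,1]$ that equals $1$ near $J'$ and is supported in
the interior of $J$. Put $\phi(s)=\max\{1-|s|,0\}$. For an interval
$\Lambda\ni0$ and $0<v\le1$, define
\begin{equation}\label{eq:nu}
 \nu_\Lambda(v)=\frac1v\int_\T\sum_\lambda
 \chi(\lambda(x))\,\phi\Bigl(\frac{\lambda'(x)}v\Bigr)\,
 \langle\delta_0,\psi_\lambda(x)\rangle^2\,dx,
 \qquad \nu_N=\nu_{[-N,N]}.
\end{equation}
The sum is over the branches of $\Lambda$, and its value lies in $[0,1]$.
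We first vary the volume.

\begin{lemma}\label{lem:volume}
There is $\beta\in(0,1)$ such that, for all large $N$,
\[
 |\nu_\Lambda(v)-\nu_N(v)|\le v^{-2}e^{-N^\beta},\qquad
 [-N,N]\subset\Lambda\subset[-N^2,N^2],\quad 0<v\le1.
\]
\end{lemma}

\begin{proof}
Use Definition~\ref{def:Morse} with $\eta=\frac14$ at the scale $N^2$, and
fix $x\notin\Theta_{N^2}$. For both $\Lambda$ and $[-N,N]$, every
eigenvalue in $J$ is then at distance at least $e^{-\sqrt N}$ from the
other eigenvalues of the same interval.

Let $(E,\psi)$ be an eigenpair for one of the two intervals, with
$E\in\supp\chi$, $\|\psi\|=1$, and $|\psi_0|\ge e^{-\sqrt N}$. Apply
Lemma~\ref{lem:centers} to that interval with $n=\lceil\sqrt N\rceil$.
There is $k\in[N/2,N-1]$ such that $k$ and $-k$ are both at distance at
least $cN$ from the centers. Let $\widehat\psi$ be the normalized
restriction of $\psi$ to $[-k,k]$. By \eqref{eq:decay},
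\[
 \|(H_x-E)\widehat\psi\|\le e^{-cN}.
\]
Each of the two intervals therefore has an eigenvalue within $e^{-cN}$ of
$E$. This eigenvalue lies in $J$, so it is isolated as above, and
$\widehat\psi$ is within $e^{-c'N}$ of a corresponding unit eigenvector.
For the original interval this eigenvector is $\pm\psi$.

We have assigned to $(E,\psi)$ an eigenpair of the other interval at
distance $O(e^{-c'N})$. The assignment is injective by orthogonality. By
\eqref{eq:FH}, it changes the corresponding summand in \eqref{eq:nu} by
$O(v^{-1}e^{-c'N})$. The eigenvectors with $|\psi_0|<e^{-\sqrt N}$
contribute $O(N^2e^{-2\sqrt N})$ in total. The argument applies in both
directions, so the two sums differ by $O(v^{-1}N^2e^{-2\sqrt N})$. Finally,
$\Theta_{N^2}$ contributes at most $v^{-1}e^{-N^{2\delta}}$ to the
difference. The lemma follows with $\beta=\min\{\delta,\frac14\}$.
\end{proof}

We next vary $v$ at a fixed volume.

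\begin{lemma}\label{lem:linear}
For every $\eta\in(0,1)$ and all large $N$, there is a number $s_N$ such
that
\[
 |\nu_N(v)-s_N|\le v^{1/2},\qquad 0<v\le e^{-10N^\eta}.
\]
\end{lemma}

\begin{proof}
Put $\theta=e^{-N^\eta}$, so that $v\le\theta^{10}$. By \eqref{eq:Cauchy},
there is $c_1>0$ with the following property. If
$g_\lambda(x)|\lambda''(x)|\ge\theta/2$ and
$|y-x|\le c_1\theta g_\lambda(x)$, then
$g_\lambda(y)\ge g_\lambda(x)/2$ and
\begin{equation}\label{eq:distortion}
 \Bigl|\frac{\lambda''(y)}{\lambda''(x)}-1\Bigr|
 \le\frac{C|y-x|}{\theta g_\lambda(x)}\le\frac12.
\end{equation}

Let $\mathcal C$ be the set of pairs $(\lambda,\xi)$ such that $\lambda$ is
a branch of $[-N,N]$, $\lambda'(\xi)=0$, and $\lambda(\xi)\in J$. For such
a pair, $g_\lambda(\xi)|\lambda''(\xi)|\ge\theta$. By
\eqref{eq:distortion}, $\lambda$ has no other critical point within
$c_1\theta g_\lambda(\xi)$ of $\xi$. For each branch, the intervals of half
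this radius are therefore disjoint. Hence $\mathcal C$ is finite and
\begin{equation}\label{eq:crude}
 \sum_{\mathcal C}\frac1{|\lambda''(\xi)|}
 \le\frac1\theta\sum_{\mathcal C}g_\lambda(\xi)\le CN\theta^{-2}.
\end{equation}

Suppose that the summand of $\lambda$ in \eqref{eq:nu} is nonzero at $x$.
Then $|\lambda'(x)|<v$, so $g_\lambda(x)|\lambda''(x)|\ge\theta/2$. By
\eqref{eq:distortion}, there is a critical point $\xi$ within
$4vg_\lambda(x)/\theta$ of $x$. Since $\lambda(x)\in\supp\chi$, we have
$\lambda(\xi)\in J$ for large $N$. Thus $x$ belongs to one of the intervals
\[
 I_{\lambda,\xi}=\{y:|y-\xi|\le8vg_\lambda(\xi)/\theta\},
 \qquad(\lambda,\xi)\in\mathcal C,
\]
which are disjoint for each $\lambda$.

On $I_{\lambda,\xi}$ we have
$\lambda''=\lambda''(\xi)(1+O(v\theta^{-2}))$, and the range of $\lambda'$
contains $[-v,v]$. By \eqref{eq:Cauchy}, the weight
$w_\lambda=\chi(\lambda)\langle\delta_0,\psi_\lambda\rangle^2$ varies there
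by $O(v/\theta)$. Substituting $s=\lambda'(y)/v$ and using $\int\phi=1$, we
get
\[
 \frac1v\int_{I_{\lambda,\xi}}w_\lambda\,\phi(\lambda'/v)\,dy
 =\frac{w_\lambda(\xi)+O(v\theta^{-2})}{|\lambda''(\xi)|}.
\]
Set $s_N=\sum_{\mathcal C}w_\lambda(\xi)/|\lambda''(\xi)|$. By
\eqref{eq:crude}, the total error is at most $CNv\theta^{-4}\le v^{1/2}$.
\end{proof}

\begin{corollary}\label{cor:bounded}
The limit $\nu(v)=\lim_{N\to\infty}\nu_N(v)$ exists for $0<v\le1$, and
\[
 \sup_{k\ge0}\nu(2^{-k})<\infty.
\]
\end{corollary}

\begin{proof}
Existence follows from Lemma~\ref{lem:volume} with $\Lambda=[-N-1,N+1]$.
Take $\eta=\beta/4$. For large $k$, put $N=\lceil k^{2/\beta}\rceil$. Then
\[
 2^{-k}\le e^{-10N^\eta},\qquad \sum_{M\ge N}e^{-M^\beta}\le e^{-k^2/2}.
\]
Apply Lemmas~\ref{lem:volume} and~\ref{lem:linear} at $v=2^{-k}$ and at
$v=2^{-k-1}$, with this same $N$. The number $s_N$ cancels, and
\[
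 |\nu(2^{-k})-\nu(2^{-k-1})|\le2\cdot2^{-k/2}+2\cdot4^{k+1}e^{-k^2/2}.
\]
The right-hand side is summable in $k$.
\end{proof}

\subsection{Real zeros and the regularity criterion}

Let $z_M(E)$ be the number of zeros of $P_{[-M,M]}(\cdot,E)$ on $\T$.

\begin{lemma}\label{lem:zeros}
For every bounded Borel set $S\subset\R$,
\[
 \limsup_{M\to\infty}\frac1{2M+1}\int_Sz_M(E)\,dE\le2\int_S\omega(E)\,dE.
\]
\end{lemma}

\begin{proof}
For all but finitely many $E$, the determinant is not identically zero in
$x$. The function
\[
 F_M(E,y)=\int_\T\log|P_{[-M,M]}(x+iy,E)|\,dx
\]
is even and convex in $y$. By Jensen's formula, its slope jumps by at least
$2\pi z_M(E)$ at $y=0$. Hence
\[
 \pi y\,z_M(E)\le F_M(E,y)-F_M(E,0),\qquad 0<y<\rho.
\]
Divide by $2M+1$ and integrate over $S$. Since the determinant is an entry
of a transfer matrix, the upper limit of the first term on the right is at
most $\int_SL(E,y)\,dE$. The second term equals
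\[
 \int\Bigl(\int_S\log|E-E'|\,dE\Bigr)d\cN_M(E').
\]
The inner integral is continuous in $E'$, so this tends to
$\int_SL(E)\,dE$ by the Thouless formula. Now divide by $\pi y$ and let
$y\downarrow0$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $L>0$ on a compact interval $J$, and suppose that $V$ has the Morse
property on $J$. For every compact subset $J'$ of the interior of $J$,
there is $C$ such that
\[
 \cN(S)\le C\Bigl(\int_S\omega(E)\,dE\Bigr)^{1/2}
 \qquad\text{for every Borel set }S\subset J'.
\]
\end{theorem}

\begin{proof}
By outer regularity, it suffices to treat open sets $S$ on which $\chi=1$.
Insert the inequality $1\le\phi(\lambda'/v)+|\lambda'|/v$ into the
definition of $\cN_M(S)$. In the first term, write
$1=\sum_j\langle\delta_j,\psi_\lambda\rangle^2$ and translate $j$ to the
origin. In the second, substitute $E=\lambda(x)$. This gives
\[
 \cN_M(S)\le\frac v{2M+1}\sum_{|j|\le M}\nu_{[-M-j,M-j]}(v)
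 +\frac1{v(2M+1)}\int_Sz_M(E)\,dE.
\]
Lemma~\ref{lem:volume}, with $N=\lceil\sqrt{2M}\rceil$, applies to all but
$O(\sqrt M)$ of the intervals in the sum. Each remaining term is at most
$1/v$. Let $M\to\infty$ with $v=2^{-k}$ fixed. Since $S$ is open,
Corollary~\ref{cor:bounded} and Lemma~\ref{lem:zeros} give
\[
 \cN(S)\le v\,\nu(v)+\frac2v\int_S\omega\le Cv+\frac2v\int_S\omega.
\]
If $0<\int_S\omega\le1$, choose $v$ comparable to $(\int_S\omega)^{1/2}$.
If the integral vanishes, let $v\to0$. If it exceeds $1$, use
$\cN(S)\le1$.
\end{proof}

\section{Reduction of the main theorem}
\label{sec:reduction}

\noindent After Theorem~\ref{thm:criterion}, the remaining task is to show
that the Morse property is prevalent. We state this as a proposition and
derive Theorem~\ref{thm:main} from it. The proposition is proved in
Sections~\ref{sec:prevalence} and~\ref{sec:morse}.

\begin{proposition}\label{prop:Morse}
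There is a prevalent set $\mathcal P_0\subset X$ such that every
$V\in\mathcal P_0$ has the Morse property on every compact interval on
which its Lyapunov exponent is positive.
\end{proposition}

An energy $E\in\Sigma$ with $L(E)=0$ is \emph{subcritical} if $\omega(E)=0$
and \emph{critical} otherwise. We quote two results about these energies.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The potentials without critical energies form a prevalent set
$\mathcal P_1\subset X$ \cite{Avila15}.
\item For Diophantine $\alpha$, the IDS is $\frac12$-H\"older continuous in
a neighborhood of every subcritical energy. This combines almost
reducibility at subcritical energies \cite{Avila23} with the estimates of
\cite{AJ10,AJ11} in the almost reducible regime.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\mathcal P=\mathcal P_0\cap\mathcal P_1$ is prevalent, because
prevalence is preserved by finite intersections \cite{HSY92}. Let
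$V\in\mathcal P$.

The set $\{L>0\}$ is open. Each of its compact subsets is thus a finite
union of sets $J'$ as in Theorem~\ref{thm:criterion}, and \eqref{eq:main}
follows. Since $\omega$ is locally bounded, $\cN(S)\le C|S|^{1/2}$ for
$S\subset J$. So $\cN$ has a density $f$ on $J$, and the choice
$S=\{f>t\}$ gives $|\{f>t\}|\le C^2t^{-2}$. This proves (ii) and the upper
bound in (iii). The lower bound is Proposition~\ref{prop:edge}.

By (A), every spectral energy either has $L>0$ or is subcritical. By (ii)
and (B), the IDS is $\frac12$-H\"older near each point of the compact set
$\Sigma$, and hence on $\R$. On a bounded interval, the Thouless formula
expresses $L$ as a smooth function plus a multiple of the Hilbert transform
of a smooth cutoff of the IDS. Privalov's theorem shows that $L$ is locally
$\frac12$-H\"older. Since $L'(E)=O(1/|E|)$ at infinity, (i) follows.
\end{proof}

\section{Nondegeneracy of localized eigenvalues for prevalent potentials}
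\label{sec:prevalence}

\noindent We exclude three configurations of localized eigenvalues: a
degenerate critical point, a crossing at a critical point, and a triple
crossing. Each imposes two equations on the single variable $x$. We
construct trigonometric polynomials that move the two equations
independently, and then apply the Borel--Cantelli lemma. The Lyapunov
exponent plays no role in this section.

\subsection{Localized branches and nondegenerate potentials}

For integers $m\ge2$, put
\[
 B=\lceil6\tau\rceil+3,\qquad \eps_m=\exp(-m^B).
\]

\begin{definition}
A branch $\lambda$ of $\Lambda$ is \emph{$m$-localized at $x$} if
$g_\lambda(x)\ge e^{-m}$ and there is an interval $K\subset\Lambda$, called
a \emph{core}, such that
\[
 |K|\le m^3,\qquad
 \|\one_{\Lambda\setminus K}\psi_\lambda(x)\|
 +\|\one_{\Lambda\setminus K}\psi_\lambda'(x)\|\le e^{-m^2}.
\]
\end{definition}

In the next definition, $\lambda_1,\lambda_2,\lambda_3$ range over branches
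of pairwise disjoint intervals $\Lambda_1,\Lambda_2,\Lambda_3$ contained in
$[-e^{\sqrt m},e^{\sqrt m}]$. Each condition involves only the branches
named in it.

\begin{definition}\label{def:nondegenerate}
A potential is \emph{nondegenerate} if the following hold for all large
$m$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\lambda_1$ is $m$-localized at $x$, then
$\max\{|\lambda_1'|,|\lambda_1''|\}\ge\eps_m$ at $x$.
\item If $\lambda_1,\lambda_2$ are $m$-localized at $x$, then
$\max\{|\lambda_1'|,|\lambda_2-\lambda_1|\}\ge\eps_m$ at $x$.
\item If $\lambda_1,\lambda_2,\lambda_3$ are $m$-localized at $x$, then
$\max\{|\lambda_2-\lambda_1|,|\lambda_3-\lambda_1|\}\ge\eps_m$ at $x$.
\item Let $\Omega_m$ be the set of $x$ at which some pair
$\lambda_1,\lambda_2$ is $m$-localized and satisfies
$|\lambda_2-\lambda_1|<\eps_m$. Then $|\Omega_m|\le\eps_m^{1/2}$.
\end{enumerate}
Let $\mathcal P_0$ be the set of nondegenerate potentials.
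\end{definition}

For fixed $m$, the pairs $(V,x)$ violating (a), (b), or (c) form an
$F_\sigma$ set. Its projection to $X$ is again $F_\sigma$, because $\T$ is
compact. The map $V\mapsto|\Omega_m|$ is Borel by Fubini's theorem. Thus
$\mathcal P_0$ is a Borel set.

\subsection{Interpolation on the cores}

Let $K\subset[-e^{\sqrt m},e^{\sqrt m}]$ be a union of at most three
disjoint intervals, each with at most $m^3$ sites. Put $d=m^{B-1}+5$. By
the \emph{jet} of a function $W$ we mean the triple $(W,W',W'')$.

\begin{lemma}\label{lem:interpolation}
For large $m$, every $x_0\in\T$, and all $w_j\in[-1,1]^3$, $j\in K$, there
is a real trigonometric polynomial $W$ of degree at most $d$, with
$\sup_\T|W|\le e^m$, whose jet at $x_0+j\alpha$ is $w_j$ for every
$j\in K$.
\end{lemma}

\begin{proof}
Write $y_j=x_0+j\alpha$ and $h=\kappa m^{-3\tau}$. By \eqref{eq:DC}, any
two nodes are at least $e^{-C\sqrt m}$ apart, and two nodes from the same
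interval are at least $h$ apart. So for each $j$, at most two indices
$i\ne j$ satisfy $\|y_i-y_j\|_\T<h/2$. With the product taken over those
indices, set
\[
 T_j(y)=\bigl(\cos^2\pi(y-y_j)\bigr)^{m^{B-1}}
 \prod_i\frac{\sin^4\pi(y-y_i)}{\sin^4\pi(y_j-y_i)}.
\]
Then $\deg T_j\le d-1$, $T_j(y_j)=1$, and
$\|T_j\|_{C^2}\le e^{C\sqrt m}$. The jet of $T_j$ vanishes at the nodes in
the product. At all remaining nodes other than $y_j$ it is $O(e^{-cm^2})$,
since $m^{B-1}h^2\ge\kappa^2m^2$.

There is a unique trigonometric polynomial $q_j$ of degree at most one such
that $q_jT_j$ has jet $w_j$ at $y_j$. Its coefficients are at most
$e^{C\sqrt m}|w_j|$. The linear map sending $(w_j)$ to the jets of
$\sum_jq_jT_j$ at the nodes differs from the identity by $O(e^{-cm^2})$ in
the maximum norm. Composing with its inverse gives exact interpolation,
with $\sup_\T|W|\le e^{C\sqrt m}$.
\end{proof}

\subsection{The probability estimate}

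Let $\xi_k$, $k\in\Z$, be independent and uniformly distributed on
$[-1,1]$. The law of
\[
 W_\xi(x)=\xi_0+\sum_{k\ge1}e^{-2\pi(\rho+1)k}
 \bigl(\xi_k\cos2\pi kx+\xi_{-k}\sin2\pi kx\bigr)
\]
is a compactly supported probability measure on $X$.

\begin{proposition}\label{prop:prevalent}
For every $V_0\in X$, the potential $V_0+W_\xi$ is almost surely
nondegenerate. In particular, $\mathcal P_0$ is prevalent.
\end{proposition}

\begin{proof}
Let $m$ be large, and put $\eps=\eps_m$ and $r=\eps^{1/4}$. All constants
are uniform in $\xi$. There are at most $e^{C\sqrt m}$ choices of the
intervals $\Lambda_i$, the cores $K_i$, and the indices of the branches
$\lambda_i$. Fix one choice and one of the conditions (a)--(c). Fix also a
phase interval $I=[x_0,x_0+r]$.

\step{Step (i): Two directions of variation.}
Define a pair of functions $F$ by the table below. Use
Lemma~\ref{lem:interpolation} to choose $W_1,W_2$ with the listed jets at
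the points $x_0+j\alpha$, for $j$ in the indicated core, and with zero jets
on the other cores.
\[
\begin{array}{c|c|c|c}
 &F&W_1&W_2\\ \hline
 \text{(a)}&(\lambda_1',\ \lambda_1'')
   &(0,1,0)\text{ on }K_1&(0,0,1)\text{ on }K_1\\
 \text{(b)}&(\lambda_1',\ \lambda_2-\lambda_1)
   &(0,1,0)\text{ on }K_1&(1,0,0)\text{ on }K_2\\
 \text{(c)}&(\lambda_2-\lambda_1,\ \lambda_3-\lambda_1)
   &(1,0,0)\text{ on }K_2&(1,0,0)\text{ on }K_3
\end{array}
\]
For a family $V+sW_1+tW_2$, regard $F$ as a function on
$\mathcal R=I\times[0,r]^2$. Suppose that, at some point
$(x_*,s_*,t_*)\in\mathcal R$, the potential has the form $V_0+W_\xi$ and
the branches involved are $m$-localized with the chosen cores. We claim
that
\begin{equation}\label{eq:transversal}
 \|\partial_{(s,t)}F-\mathrm{Id}\|\le\tfrac12,\qquad
 |\partial_xF|\le r^{-1}\qquad\text{throughout }\mathcal R.
\end{equation}

Let $\lambda=\lambda_i$, with eigenvector $\psi$. Let $W$ be $W_1$ or
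$W_2$, with prescribed jet $(w_0,w_1,w_2)$ on $K_i$. Let $p$ be the
quadratic polynomial with this jet at $x_*$, and let $\Delta(x)$ be the
diagonal matrix with entries $W(x+j\alpha)-p(x)$. The derivative of
$\lambda$ in the direction $W$ is
\[
 \partial_W\lambda(x)=p(x)+\langle\psi(x),\Delta(x)\psi(x)\rangle.
\]
At $x_*$, the entries of $\Delta,\Delta',\Delta''$ are $O(re^{2m})$ on
$K_i$ and $O(e^{2m})$ elsewhere, by Bernstein's inequality. A derivative of
order at most two of the last term is a sum of expressions
$\langle\psi^{(a)},\Delta^{(b)}\psi^{(c)}\rangle$ with $a+b+c\le2$. In each
of them, one of the two vectors is $\psi$ or $\psi'$, and so has norm at
most $e^{-m^2}$ outside $K_i$. With \eqref{eq:Cauchy}, this gives
\[
 \partial_W\lambda^{(k)}=w_k+O(e^{Cm-m^2})
 \quad\text{at }(x_*,s_*,t_*),\qquad k=0,1,2.
\]
Since $g_\lambda\ge e^{-m}$ at this point, $\lambda$ is holomorphic and
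bounded on the polydisc of radius $e^{-3m}$ about it. Its partial
derivatives of order at most four are therefore $O(e^{12m})$ on
$\mathcal R$. As $re^{12m}\to0$, \eqref{eq:transversal} follows.

\step{Step (ii): The excluded area.}
Under the assumption of Step (i), divide $I$ into $O(1/\eps)$ pieces of
length at most $r\eps$. By \eqref{eq:transversal}, the set of $(s,t)$ for
which both components of $F$ are smaller than $\eps$ in modulus somewhere
on a given piece has diameter $O(\eps)$. Hence the chosen data violate the
chosen condition at some $x\in I$ only for a set of $(s,t)\in[0,r]^2$ of
area $O(\eps)$. If the assumption of Step (i) fails, no potential
$V_0+W_\xi$ in the family gives such a violation.

\step{Step (iii): Averaging.}
Freeze $\xi_k$ for $|k|>d$, and let $Q=[-1,1]^{2d+1}$ be the cube of the
other coordinates. In these coordinates $W_1$ and $W_2$ have entries at
most $2e^{m+2\pi(\rho+1)d}$. Since $r=\exp(-m^B/4)$, the entries of
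$sW_1+tW_2$ are at most $1/d$ for $(s,t)\in[0,r]^2$. Put $Q'=(1+1/d)Q$, so
that $|Q'|\le C|Q|$. For every Borel set $\mathcal B\subset Q$, Fubini's
theorem gives
\begin{equation}\label{eq:average}
 r^2|\mathcal B|=\int_{Q'}
 \bigl|\{(s,t)\in[0,r]^2:\xi+sW_1+tW_2\in\mathcal B\}\bigr|\,d\xi.
\end{equation}
By Step (ii), a violation at some $x\in I$ has probability
$O(\eps r^{-2})$. Sum over $O(1/r)$ intervals $I$ and over the discrete
choices. Since $\eps=r^4$, the probability that one of (a)--(c) fails is at
most $e^{C\sqrt m}r$.

For (d), fix $x$ and use the directions chosen for (b). By
\eqref{eq:transversal}, the inequality $|\lambda_2-\lambda_1|<\eps$
confines $t$ to a set of length $O(\eps)$ for each $s$. So
\eqref{eq:average} bounds the probability that $x\in\Omega_m$ by
$e^{C\sqrt m}\eps/r=e^{C\sqrt m}r^3$. By Fubini's theorem and Markov's
inequality, $|\Omega_m|>r^2$ has probability at most $e^{C\sqrt m}r$.

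These bounds are summable in $m$, and the Borel--Cantelli lemma completes
the proof.
\end{proof}

\section{From localized eigenvalues to the Morse property}
\label{sec:morse}

\noindent We now show that a nondegenerate potential has the Morse property
wherever the Lyapunov exponent is positive. The centers of
Lemma~\ref{lem:centers} are grouped into well-separated clusters, each of
which carries at most one eigenvalue near the given energy. By
nondegeneracy, at most two of these eigenvalues resonate. We treat the two
possibilities directly, with no induction on scales.

Fix $V\in\mathcal P_0$, a compact interval $J$ on which $L\ge\gamma>0$, and
$\eta\in(0,1)$. Let $D$ be given by Lemma~\ref{lem:centers}. Put $A=2B+3$,
choose $\delta>0$ with $2(B+1)A^D\delta<\eta$, and for large $N$ set
$n=\lceil N^\delta\rceil$.

\subsection{Clusters of centers}

Fix an interval $\Lambda\subset[-N,N]$ and a pair $(x,E)\in\T\times J$. Let
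$Z$ be the set of centers at scale $n$. There are at most $D-1$ distances
between consecutive centers. So for some $s\in\{0,\ldots,D-1\}$, none of
them lies in $(\ell,\ell^A]$, where $\ell=n^{A^s}$. Put
\[
 m=\ell^2,\qquad R=m^{B+1},\qquad \eps=\eps_m.
\]
For large $N$,
\begin{equation}\label{eq:scales}
 N\le e^{\sqrt m},\qquad \eps^6\ge e^{-R}\ge e^{-N^\eta}.
\end{equation}
The centers split into at most $D$ clusters $Z_i$, of diameter at most
$D\ell$ and with mutual distances greater than $\ell^A=R\ell$.

We attach an admissible interval $\Lambda_i\supset Z_i$ to each cluster. If
$Z_i$ contains the right endpoint of $\Lambda$, this is also the right
endpoint of $\Lambda_i$. Otherwise $j=\max Z_i+R$ is regular, and we use
the right endpoint of $I(j)$. The left endpoint is chosen in the same way.
The intervals $\Lambda_i$ are pairwise disjoint. All sites of
$\Lambda\setminus\bigcup_i\Lambda_i$, and all newly created endpoints, are
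at distance at least $R$ from $Z$.

Call $i$ \emph{active} if $H_{\Lambda_i}(x)$ has an eigenvalue within
$e^{-m}$ of $E$.

\begin{lemma}\label{lem:clusters}
For large $N$, the following hold.
\begin{enumerate}
\item For active $i$, exactly one branch $\lambda_i$ of $\Lambda_i$
satisfies $|\lambda_i(x)-E|\le e^{-m}$. It is $m$-localized at $x$.
\item Its eigenvector $\varphi_i=\psi_{\lambda_i}$ satisfies
\[
 \|(H_\Lambda(y)-\lambda_i(y))\varphi_i(y)\|\le\eps^{30},
 \qquad|y-x|\le\eps.
\]
\item Let $\psi$ be a unit eigenvector of $H_\Lambda(x)$ with eigenvalue
$E'$, where $|E'-E|\le\eps$. With $c_i=\langle\psi,\varphi_i(x)\rangle$,
\[
 \Bigl\|\psi-\sum_{i\text{ active}}c_i\varphi_i(x)\Bigr\|\le\eps^{30},
 \qquad |c_i|\,|E'-\lambda_i(x)|\le\eps^{30}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $H_{\Lambda_i}(x)$ has two eigenvalues $E_1,E_2$ within
$2e^{-m}$ of $E$, with orthonormal eigenvectors $u,w$. Their Wronskian
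vanishes at the left boundary and has increments $(E_1-E_2)u_jw_j$. It is
therefore bounded everywhere by $4e^{-m}$. Let $G$ be the interval of sites
of $\Lambda_i$ within $2\ell$ of the convex hull of $Z_i$. At the first
site of $G$ and the preceding site, the Wronskian bound shows that some
unit vector $f=au+bw$ has both entries at most $2e^{-m/2}$. Since
$\|(H_{\Lambda_i}(x)-E_1)f\|\le4e^{-m}$, the recurrence gives
\[
 \|\one_Gf\|\le e^{C\ell-m/2}=o(1).
\]
By \eqref{eq:decay}, $f$ is also $o(1)$ in norm outside $G$, a
contradiction. This proves uniqueness in (i), and shows that
$g_{\lambda_i}(x)\ge e^{-m}$.

For $|y-x|\le e^{-2m}$, we have $g_{\lambda_i}(y)\ge e^{-m}/2$, and
\eqref{eq:decay} applies to $\varphi_i(y)$. Let $K_i$ consist of the sites
of $\Lambda_i$ within $m^3/4$ of the convex hull of $Z_i$. Then
$|K_i|\le m^3$ and
\[
 \|\one_{\Lambda_i\setminus K_i}\varphi_i(y)\|\le e^{-cm^3},\qquad
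 \|\varphi_i''(y)\|\le Ce^{2m}.
\]
A difference quotient with step $e^{-2m^2}$ gives
\[
 \|\one_{\Lambda_i\setminus K_i}\varphi_i'(x)\|
 \le2e^{2m^2-cm^3}+Ce^{2m-2m^2}.
\]
Hence $\lambda_i$ is $m$-localized at $x$, with core $K_i$.

The error in (ii) comes only from the values of $\varphi_i(y)$ at the new
endpoints. By \eqref{eq:decay} it is $O(e^{-cR})$, which is smaller than
any fixed power of $\eps$.

For (iii), \eqref{eq:decay} shows that $\psi$ has norm $O(e^{-cR})$ outside
$\bigcup_i\Lambda_i$, and that
\[
 \|(H_{\Lambda_i}(x)-E')\one_{\Lambda_i}\psi\|=O(e^{-cR}).
\]
Apart from $\lambda_i(x)$ for active $i$, every eigenvalue of
$H_{\Lambda_i}(x)$ is at distance at least $e^{-m}/2$ from $E'$. This gives
the first estimate. The second follows by pairing (ii) with $\psi$.
\end{proof}

\subsection{One or two resonant clusters}

Let $\lambda$ be a branch of $\Lambda$ with $\lambda(x)\in J$, and carry
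out the preceding construction with $E=\lambda(x)$.

\begin{lemma}\label{lem:cases}
For large $N$, the following hold.
\begin{enumerate}
\item $|\lambda'(x)|+g_\lambda(x)|\lambda''(x)|\ge\eps^6$.
\item If $x\notin\Omega_m$, then $g_\lambda(x)\ge\eps^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unless indicated otherwise, all quantities are evaluated at $x$. Number the
active clusters so that $|\lambda_i-E|$ is nondecreasing.
Lemma~\ref{lem:clusters}(iii), applied to $\psi_\lambda$, shows that there
is an active cluster and that $|\lambda_1-E|\le C\eps^{30}$. By
Lemma~\ref{lem:clusters}(i) and \eqref{eq:scales},
Definition~\ref{def:nondegenerate} applies to the branches $\lambda_i$.

\step{Step (i): One resonant cluster.}
Assume that $|\lambda_i-E|>\eps^4$ for every active $i\ge2$. By
Lemma~\ref{lem:clusters}(iii), every unit eigenvector of $H_\Lambda$ with
eigenvalue within $\eps^4/2$ of $E$ is within $C\eps^{26}$ of
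$\pm\varphi_1$. There is thus only one such eigenvalue, and
$g_\lambda\ge\eps^4/2$. In particular, (ii) holds.

Put $h=\eps^{10}$. For $|y-x|\le h$, all eigenvalues move by $O(h)$. The
eigenvalue of $H_\Lambda(y)$ near $\lambda_1(y)$ supplied by
Lemma~\ref{lem:clusters}(ii) must therefore be $\lambda(y)$. Together with
\eqref{eq:Cauchy}, this gives
\[
 |\lambda(y)-\lambda_1(y)|\le\eps^{30},\qquad
 |\lambda'''(y)-\lambda_1'''(y)|\le C\eps^{-8},\qquad|y-x|\le h.
\]
By Taylor's formula at $x\pm h$,
\[
 |\lambda'-\lambda_1'|+|\lambda''-\lambda_1''|
 \le C\eps^{30}h^{-2}+Ch\eps^{-8}\le C\eps^2.
\]
Condition (a) now yields $\max\{|\lambda'|,|\lambda''|\}\ge\eps/2$. Hence
$|\lambda'|+g_\lambda|\lambda''|\ge\eps^5/4$, which proves (i).

\step{Step (ii): Two resonant clusters.}
Assume instead that $|\lambda_2-E|\le\eps^4$. Then $x\in\Omega_m$, so only
(i) needs proof. Conditions (b) and (c) give
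\[
 |\lambda_1'|\ge\eps,\qquad|\lambda_2'|\ge\eps,\qquad
 |\lambda_i-E|\ge\eps/2\quad(i\ge3).
\]
Let $\Pi$ be the plane spanned by $\varphi_1$ and $\varphi_2$. Its unit
vectors satisfy $\|(H_\Lambda-E)f\|\le2\eps^4$. So $H_\Lambda$ has at least
two eigenvalues within $2\eps^4$ of $E$. On the other hand, by
Lemma~\ref{lem:clusters}(iii), every unit eigenvector with eigenvalue
within $\eps/4$ of $E$ is within $C\eps^{29}$ of $\Pi$. Consequently there
are exactly two such eigenvalues, $\lambda$ and $\mu$, and
\[
 g_\lambda=|\lambda-\mu|\le2\eps^4.
\]

The matrix $H_\Lambda'$ is diagonal, and $\varphi_1,\varphi_2$ have
disjoint supports. The compression of $H_\Lambda'$ to $\Pi$ therefore has
determinant $\lambda_1'\lambda_2'$. The pair $\psi_\lambda,\psi_\mu$ is
within $C\eps^{29}$ of an orthonormal basis of $\Pi$. With
$w=\langle\psi_\mu,H_\Lambda'\psi_\lambda\rangle$, we obtain
\[
 |\lambda'\mu'-w^2|\ge|\lambda_1'\lambda_2'|-C\eps^{29}\ge\eps^2/2.
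\]
If $|\lambda'|\ge\eps^3$, then (i) holds. Otherwise $w^2\ge\eps^2/3$. In
the second formula of \eqref{eq:FH}, the terms other than that of $\mu$ add
up to $O(1/\eps)$. Hence
\[
 g_\lambda|\lambda''|\ge2w^2-Cg_\lambda/\eps\ge\eps^2/2,
\]
and (i) holds in this case too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Morse}]
The set $\mathcal P_0$ is prevalent by Proposition~\ref{prop:prevalent}.
For $V,J,\eta,\delta$ as fixed in this section, let $\Theta_N$ be the union
of the sets $\Omega_m$ over the $D$ values $m=n^{2A^s}$, $0\le s<D$. By
condition (d),
\[
 |\Theta_N|\le D\exp(-n^{2B}/2)\le e^{-N^\delta}.
\]
Lemma~\ref{lem:cases} and \eqref{eq:scales} give both parts of
Definition~\ref{def:Morse}.
\end{proof}

\appendix
\section{Proof of the lower bound at gap edges}
\label{app:edge}

\noindent The lower bound in Theorem~\ref{thm:main}(iii) holds for every
analytic potential. We construct a trial vector of short support and show
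that it remains concentrated near the edge on a phase interval of
square-root length.

\begin{proposition}\label{prop:edge}
Let $V\in X$, and let $E_*$ be an endpoint of a component of
$\R\setminus\Sigma$ with $L(E_*)>0$. There is $c>0$ such that
$\cN([E_*-t,E_*+t])\ge c\sqrt t$ for $0<t\le1$.
\end{proposition}

\begin{proof}
By monotonicity, it suffices to treat small $t$. Since $E_*\in\Sigma$,
there are a phase $x_0$ and a solution of $H_{x_0}u=E_*u$ with
$|u_j|\le u_0=1$ for all $j$; see, for example, \cite{AJ10}. Use
Lemmas~\ref{lem:centers} and~\ref{lem:decay} with $J=\{E_*\}$,
$\gamma=L(E_*)$, and $n=\lceil4\gamma^{-1}\log(1/t)\rceil$. Only $O(n)$
sites of $[-n^2,n^2]$ are singular. So there is $k\in[1,n^2-1]$ such that
$\pm k$ and $\pm(k+1)$ are regular. By \eqref{eq:onestep}, the normalized
restriction $\psi$ of $u$ to $[-k,k]$ satisfies
$\|(H_{x_0}-E_*)\psi\|\le t$.

Assume that the gap lies to the right of $E_*$; in the other case, reverse
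the sign of $T_x$ below. Fix $E_0$ in the gap and put
\[
 T_x=(E_0-E_*)^{-1}-(E_0-H_x)^{-1},\qquad
 f(x)=\langle\psi,T_x\psi\rangle.
\]
The spectral theorem gives $c|H_x-E_*|\le T_x\le C|H_x-E_*|$. Hence $f\ge0$
and $f(x_0)\le Ct$. Also $|f''|\le C$, since the resolvent at $E_0$ is
smooth in $x$ in operator norm. A nonnegative function on $\T$ with
$|f''|\le C$ satisfies $(f')^2\le2Cf$. Therefore $f\le Ct$ on
\[
 I=[x_0-\sqrt t,\,x_0+\sqrt t].
\]
By Markov's inequality, there is $C_1$ such that the interval
$S=[E_*-C_1t,E_*+C_1t]$ satisfies
$\langle\psi,\one_S(H_x)\psi\rangle\ge\frac12$ for all $x\in I$.

By \eqref{eq:DC}, two visits of an orbit to $I$ are at least
$ct^{-1/(2\tau)}>2n^2$ steps apart. For each $x$, the translates
$\psi(\cdot-j)$ with $x+j\alpha\in I$ are thus orthonormal. Each of them
has expectation at least $\frac12$ for the projection $\one_S(H_x)$. By the
ergodic theorem, for almost every $x$,
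\[
 \cN(S)=\lim_{M\to\infty}\frac1M
 \operatorname{tr}\bigl(\one_{[1,M]}\one_S(H_x)\bigr)
 \ge\frac{|I|}2=\sqrt t.
\]
Replacing $t$ by $t/C_1$ completes the proof.
\end{proof}

\end{document}
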